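\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\title{The symmetric QR algorithm takes\\
$\Theta(n\log\log(1/\delta))$ steps in the worst case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an absolute constant, the worst case number of steps of the
QR algorithm with Wilkinson's shift on real symmetric tridiagonal matrices. All
$n$ eigenvalues are deflated at tolerance $\delta$ within
$O(n\log\log(1/\delta))$ steps, with no hypothesis on the spectrum, and this
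order is attained. The classical bound is $O(n\log(1/\delta))$. The new bound is
amortized: a single eigenvalue may take $\log(1/\delta)$ steps, up to a constant,
but such delays are repaid by later eigenvalues. The bound also holds for the
explicitly shifted algorithm in floating point arithmetic, down to tolerances
comparable to the unit roundoff. The proof follows the spectral measure, on which
QR steps act linearly, across deflations.
\end{abstract}

\noindent{\bf MSC-class:} 65F15; 65Y20; 37N30; 37J35.

\section{Introduction}

The QR algorithm with Wilkinson's shift is the classical method for computing the
eigenvalues of a real symmetric tridiagonal matrix. Let $T$ be a Jacobi matrix,
with diagonal entries $a_1,\dots,a_n$ and off-diagonal entries
$b_1,\dots,b_{n-1}>0$. The step with shift $s$ is
\begin{equation}\label{step}
F_s(T)=Q^\top TQ,\qquad T-s=QL,
\end{equation}
where $Q$ is orthogonal and $L$ is lower triangular with positive diagonal. With
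this convention eigenvalues emerge at the top; reversing the indices gives the QR
form. \emph{Wilkinson's shift} $\omega(T)$ is an eigenvalue of the top $2\times2$
block nearest to $a_1$. A \emph{sweep} replaces $T$ by $F_{\omega(T)}(T)$ and
costs $O(n)$ operations. How many sweeps does it take to find all the eigenvalues?

Two kinds of answer are available. The first is global. Wilkinson \cite{W} proved
that $b_1$ always tends to zero. Dekker and Traub \cite{DT}, and then Hoffmann and
Parlett \cite{HP}, obtained a uniform linear rate, which gives $O(n\log(1/\delta))$
sweeps at tolerance $\delta$. As far as we know, this has remained the best bound
valid for all inputs; see \cite{BGS1} for the history. Convergence in floating
point arithmetic was proved under additional assumptions by Sanderson \cite{San}.
Banks, Garza-Vargas and Srivastava \cite{BGS2}, who discuss his work, obtained a
logarithmic bound in finite precision for a different, randomized, strategy.

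The second kind of answer is asymptotic. Steps with a fixed shift are interpolated
by Toda flows \cite{Symes,DNT}, which are solved by Moser's spectral variables
\cite{Moser}. Leite, Saldanha, Mart\'inez Torres and Tomei \cite{LSMT}, extending
\cite{LST1}, linearize these flows in charts that contain the limit points of the
orbits. Coordinates of this type give a detailed picture of Wilkinson's iteration
on a fixed isospectral manifold. Convergence is eventually at least quadratic, and
may be exactly quadratic \cite{LST2}. If no three eigenvalues are in arithmetic
progression, all but boundedly many sweeps near deflation are cubic \cite{LST3};
see also \cite{AMS}. This suggests $\log\log(1/\delta)$ sweeps per eigenvalue. But
the constants and neighborhoods depend on the spectrum, so no worst case bound
follows. We show that the suggestion is false for individual eigenvalues and true
in total, for every matrix.

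\medskip
We first say precisely what is counted. Fix $0<\delta\le1/10$. Split a symmetric
tridiagonal matrix at its zero off-diagonal entries and drop signs, to obtain a
list of Jacobi matrices, called \emph{blocks}. A \emph{run} is any sequence of the
following moves.
\begin{itemize}
\item \emph{Sweep} a block for which $b_1>\delta$.
\item \emph{Cut} a block into two, at any position $k$ for which $b_k\le\delta$.
\end{itemize}
This includes the policy of testing only $b_1$ and the policy of cutting wherever
possible. A run is \emph{complete} when all blocks have order one. Their entries
are then the eigenvalues of a symmetric matrix within $n\delta$ of the input.

\begin{theo}\label{main}
There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
\item Every run on an $n\times n$ symmetric tridiagonal matrix of norm at most $1$
contains at most $Cn\log\log(1/\delta)$ sweeps.
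\item For each $n\ge3$ there is such a matrix on which, for all $\delta\le c$,
every complete run contains at least $cn\log\log(1/\delta)$ sweeps.
\end{enumerate}
\end{theo}

Thus the algorithm finds all eigenvalues in $O(n^2\log\log(1/\delta))$ operations.
Other methods have a smaller asymptotic operation count \cite{BP}; our subject is
the QR algorithm itself. No shift computed from the current block by a bounded
number of arithmetic operations and square roots improves on Wilkinson's by more
than a constant factor (Remark \ref{algebraic}).

The upper bound survives rounding, although sweeps are not forward stable
\cite{PL}. We use the standard model of floating point arithmetic, with unit
roundoff $u$ and no underflow or overflow.

\begin{theo}\label{float}
There are absolute constants $c,C>0$ such that, if $\|T\|\le1/2$, $\delta\ge Cu$
and $nu\log\log(1/\delta)\le c$, then every run on $T$ whose sweeps are computed
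in floating point arithmetic by the explicitly shifted formulas
\eqref{rec}--\eqref{out} contains at most $Cn\log\log(1/\delta)$ sweeps.
\end{theo}

These results cannot be proved one eigenvalue at a time. For a single eigenvalue,
the order of the classical bound is correct.

\begin{theo}\label{slow}
For every $m\ge1$ there is a Jacobi matrix of order at most $m+3$, with norm at
most $1$ and $b_1\ge16^{-3}$, such that each of the first $m$ sweeps divides $b_1$
by exactly $16$.
\end{theo}

The idea behind the upper bound is short. A sweep multiplies the spectral measure
by $(x-s)^{-2}$. Removing a converged first row multiplies it, roughly, by
$(x-a_1)^2$. Far from $s\approx a_1$ the two factors cancel. Now a long wait for an
eigenvalue is possible only if the measure has significant mass at many different
distances from it. We record each such distance by a \emph{mark}: an inequality
saying that the mass at that distance outweighs the mass farther out. Marks survive
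sweeps and cuts. They force the search for the next eigenvalue to begin at the
smallest marked distance or below it, so each cut uses up only a bounded number of
them. Hence $O(n)$ marks are ever created, and each accounts for
$O(\log\log(1/\delta))$ sweeps.

Section \ref{examples} contains the examples behind the lower bounds. Section
\ref{epochs} studies the sweeps between two cuts. Section \ref{marks} introduces
marks and proves the upper bound, for a class of inexact sweeps. Section
\ref{rounding} shows that floating point sweeps belong to this class. Standard
facts about divided differences are collected in the Appendix.

Our constants are large, and we do not explain the average of about two sweeps per
eigenvalue seen in practice \cite{Parlett}. We also leave open relative deflation
criteria and the rounding analysis of implicitly shifted sweeps.

\section{Notation and two examples}\label{examples}

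\subsection{Notation}

Norms are Euclidean or operator norms. The letter $C$ and the symbol $O(\cdot)$
refer to absolute constants, which may change from line to line. The top
$k\times k$ block of $T$ is $T_{[k]}$. The \emph{spectral measure} $\mu_T$ is
defined by $\int f\,d\mu_T=\av{e_1,f(T)e_1}$. The map $T\mapsto\mu_T$ is a
bijection from Jacobi matrices of order $n$ to probability measures with $n$ atoms.
Set $b_k=0$ for $k\ge n$, $P_0=1$ and
\[
P_k=b_1\cdots b_k=\min\{\|p(T)e_1\|:\ p\text{ monic of degree }k\}.
\]
Spectral measures and the products $P_k$ are also the basic tools of \cite{BGS1}.

Let $T'=F_s(T)$ and $\tau=L_{11}$ in \eqref{step}. Then $(T-s)Qe_1=\tau e_1$, so
that
\begin{equation}\label{linear}
d\mu_{T'}=\frac{\tau^2}{(x-s)^2}\,d\mu_T,\qquad
\|(T'-s)p(T')e_1\|=\tau\|p(T)e_1\|,\qquad P_{k+1}(T')\le\tau P_k(T)
\end{equation}
for all polynomials $p$ and all $k\ge0$. From $T'L=LT$ we also get
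$b_k'=b_kL_{kk}/L_{k+1,k+1}$. If $s$ is an eigenvalue of $T$, we define $F_s(T)$
by continuity in $s$ (see \eqref{rec}--\eqref{out}). In that case $b_1'=0$ and the
other off-diagonal entries are positive.

\subsection{$3\times3$ matrices}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $T$ be a $3\times3$ Jacobi matrix with $\|T\|\le1$, and let $s=\omega(T)$. Since
$(a_1-s)(a_2-s)=b_1^2$,
\[
|\det(T-s)|=b_2^2\,|a_1-s|\ge P_2^2/2 .
\]
The diagonal entries of $L$ are at most $2$. Hence $L_{11}\ge P_2^2/8$ and
$P_2(T')=P_2L_{11}/L_{33}\ge P_2^3/16$. Starting from
\[
T_*=\frac13\begin{pmatrix}1&1&0\\1&0&1\\0&1&0\end{pmatrix},
\]
we get $P_2\ge4\cdot36^{-3^t}$ after $t$ sweeps. A cut requires $P_2\le\delta$, and
therefore at least $\log_3\log_{36}(4/\delta)$ sweeps. Take the direct sum of
$\lfloor n/3\rfloor$ copies of $T_*$ and a zero matrix.
\end{proof}

\begin{remark}\label{algebraic}
Suppose instead that each shift is obtained from the entries of the current block,
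and finitely many fixed rational constants, by a bounded number of field operations
and square roots. Comparisons are free. After $t$ steps on $T_*$, all numbers
involved lie in a field of degree $2^j$ with $j\le Mt$, and have logarithmic Weil
height at most $M^t$, where $M$ depends on the strategy. The characteristic
polynomial of $3T_*$ is the irreducible cubic $x^3-x^2-2x+1$. So no shift is an
eigenvalue, and $b_1,b_2\ne0$. Liouville's inequality \cite[\S1.5]{BG} says that a
nonzero algebraic number of degree $d$ and height $h$ has modulus at least
$e^{-dh}$. Thus Theorem \ref{main}(2) holds for any such strategy, with $c$
depending on $M$.
\end{remark}

\subsection{A slow eigenvalue}

We use the log-normal distribution, which is merely rescaled when it is multiplied
by a power of $x$.

\begin{proof}[Proof of Theorem \ref{slow}]
Let $\log X$ be a centered Gaussian variable of variance $\log4$, so that
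$\EE X^k=2^{k^2}$. Let $\nu$ be $3/4$ times the law of $X$ plus $1/4$ times the law
of $-X$. Its moments are $M_k=2^{k^2}$ for even $k$ and $M_k=2^{k^2-1}$ for odd
$k$. They begin $1,1,16,256$, so the infinite Jacobi matrix of $\nu$ has top block
\[
J_2=\begin{pmatrix}1&\sqrt{15}\\ \sqrt{15}&15\end{pmatrix}.
\]
The eigenvalues of $J_2$ are $0$ and $16$, and Wilkinson's shift is $0$.

Let $J_n$ be the top $n\times n$ block. By strict interlacing we may choose
$n\in\{m+2,m+3\}$ with $J_n$ invertible. The moments of $\mu_{J_n}$ agree with those
of $\nu$ up to order $2n-1\ge2m+3$. For $0\le t\le m$, let $T_t$ be the Jacobi
matrix with spectral measure proportional to $x^{2(m-t)}\mu_{J_n}$. Since
$M_{k+2j}/M_{2j}=16^{jk}M_k$, the top block of $T_t$ is $16^{m-t}J_2$. So
$\omega(T_t)=0$, and by \eqref{linear} a sweep takes $T_t$ to $T_{t+1}$.

It remains to bound $\|T_0\|=\|J_n\|$. In $L^2(\nu)$ we have $\|x^k\|=2^{2k^2}$. The
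Gram matrix of the normalized monomials has entries $2^{-(i-j)^2}$, halved when
$i-j$ is odd. Its off-diagonal row sums are less than $2/3$, so its spectrum lies in
$[1/3,5/3]$. Hence $\|xp\|\le\sqrt5\,2^{4n-2}\|p\|$ whenever $\deg p<n$, and
$\|J_n\|\le16^n$. The required matrix is $16^{-n}T_0$.
\end{proof}

\section{Sweeps between two cuts}\label{epochs}

We treat exact and rounded sweeps together. A symmetric tridiagonal matrix
$\tilde T$ is an \emph{$\varepsilon$-perturbation} of $T$ if
$|\tilde a_k-a_k|\le\varepsilon$ and $|\tilde b_k-b_k|\le\varepsilon b_k$ for all
$k$. An \emph{$\varepsilon$-sweep} takes $T$ to an $\varepsilon$-perturbation of
$F_s(\hat T)$, where $\hat T$ is an $\varepsilon$-perturbation of $T$ and
$|s-\omega(T)|\le\varepsilon$. From now on $\gamma=\varepsilon/\delta$ is at most a
small absolute constant, and
\[
\Lambda=\max\{\Lambda_0,\log(1/\delta)\},\qquad K=\Lambda^7 .
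\]
The absolute constant $\Lambda_0$ is chosen last, and is large compared with all
the constants in the estimates below.

An \emph{epoch} is a sequence $T_0,\dots,T_\ell$ of blocks of norm at most $2$ such
that, for $t<\ell$, we have $b_1(T_t)>\delta$ and an $\varepsilon$-sweep with shift
$s_t$ takes $T_t$ to $T_{t+1}$. We allow $\ell=0$. Write $b(t)=b_1(T_t)$, and call
$z=a_1(T_\ell)$ the \emph{endpoint} of the epoch. For $\varepsilon=0$, the argument
for item (1) below is that of Hoffmann and Parlett \cite{HP}.

\begin{prop}[Linear convergence]\label{lin}
In an epoch the following hold.
\begin{enumerate}
\item $b(t')\le C(3/4)^{(t'-t)/3}\,b(t)$ for $t\le t'\le\ell$. In particular
$\ell\le C\Lambda$.
\item $|a_1(T_t)-z|+\sum_{t\le t'<\ell}|s_{t'}-z|\le Cb(t)$.
\item $\|(T_t-z)^2e_1\|\le Cb(t-1)^2$ for $1\le t\le\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider one sweep $T\mapsto T'$. Let $q$ be the unit vector with
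$(\hat T-s)q=\tau e_1$, and put $q_3=0$ if $T$ has order two. As
$|\omega(T)-a_1|\le b_1$, the first row of this equation gives
\[
\tau\le(\sqrt2+O(\gamma))\,b_1\sqrt{1-q_3^2}.
\]
By \eqref{linear}, each of $b_1'$, $|a_1'-s|$ and $|a_1-s|$ is at most $2b_1$. Let
$y=(y_1,y_2,0,\dots,0)^\top$, where $(y_1,y_2)$ is a unit eigenvector of $T_{[2]}$
for $\omega(T)$. Then $|y_2|\le|y_1|$ and
$\tau y_1=\av{(\hat T-s)y,q}=b_2y_2q_3+O(\varepsilon)$, so
\[
\tau\le b_2|q_3|+O(\varepsilon).
\]
If $b_2\le\delta/2$, then $b_1'\le\delta$ and this sweep is the last one. Otherwise
we multiply the two bounds and obtain $\tau^2\le(2^{-1/2}+O(\gamma))b_1b_2$. Put
$\Psi=b_1^2b_2=P_1P_2$. By \eqref{linear}, $\Psi'\le(1+O(\gamma))b_1\tau^2$ and
$b_1'\le(1+O(\gamma))\tau$. Therefore
\[
\Psi'\le3b_1^3,\qquad \Psi'\le\tfrac34\Psi,\qquad (b_1')^3\le2\Psi .
\]
These give $b(t')^3\le6(3/4)^{t'-t-2}b(t)^3$ for $t+2\le t'<\ell$. The other cases
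of (1) follow from $b_1'\le2b_1$. Item (2) follows by summing geometric series.

For (3), let $S=F_s(\hat T)$ in the sweep from $T_{t-1}$, and let $b=b(t-1)$. By
\eqref{linear}, $\|(S-s)e_1\|\le2b$ and $\|(S-s)^2e_1\|\le4b^2$. Since
$|s-z|\le Cb$, we get $\|(S-z)^2e_1\|\le Cb^2$. In terms of the entries of $S$, the
nonzero coordinates of this vector are $(a_1-z)^2+b_1^2$, $b_1(a_1+a_2-2z)$ and
$b_1b_2$. An $\varepsilon$-perturbation changes them by $O(\varepsilon b)=O(b^2)$.
\end{proof}

We now attach a distance to each time $1\le t<\ell$. Let $\beta_t=\|(T_t-z)e_1\|$,
so that $\beta_t\ge b(t)>\delta$. The region $|x-z|\le\beta_t/2$ contributes at most
a quarter of $\beta_t^2=\int(x-z)^2d\mu_{T_t}$. The rest of the spectrum is covered
by $O(\Lambda)$ sets $d<|x-z|\le2d$. So we may choose $d_t\in[\beta_t/2,4)$ with
\begin{equation}\label{dt}
d_t^2\;\mu_{T_t}\{|x-z|>d_t\}\ge\frac{\beta_t^2}{C\Lambda}.
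\end{equation}
Multiplying by $d_t^2$ and taking square roots,
\begin{equation}\label{fourth}
d_t\beta_t\le C\sqrt\Lambda\;\|(T_t-z)^2e_1\| .
\end{equation}

\begin{prop}[Long epochs have many scales]\label{scales}
For each $d>0$, there are $O(\log\Lambda)$ times $t$ with $d\le d_t<Kd$.
\end{prop}

\begin{proof}
At the first such time, $b(t)\le2Kd$. By Proposition \ref{lin}(1), after $O(\log K)$
more sweeps we have $b(t)\le d/K$ for the rest of the epoch. From then on
$x_t=Kb(t)/(2d)$ lies in $[\delta,1/2]$ for $t<\ell$. Let $t<t'$ be two of the
remaining times. By \eqref{fourth} and Proposition \ref{lin},
\[
b(t')\le C\sqrt\Lambda\;b(t'-1)^2/d\le C\sqrt\Lambda\;b(t)^2/d,
\]
so $x_{t'}\le x_t^2$. This can happen only $O(\log\Lambda)$ times.
\end{proof}

\section{Counting sweeps across cuts}\label{marks}

\subsection{Weights}

We need substitutes for the powers $x^{2m}$ that vanish near the origin and still
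have nonnegative even derivatives. For $r>0$ and an integer $0\le m\le\Lambda^3+1$,
put $y=|x|-r$ and define the smooth even function
\[
f_{m,r}(x)=y^{2m}e^{-Kr/y}\quad\text{if }y>0,\qquad
f_{m,r}(x)=0\quad\text{otherwise}.
\]

\begin{lemma}\label{weights}
\begin{enumerate}
\item For $0\le j\le m$, the derivative $f_{m,r}^{(2j)}$ is a nonnegative,
nondecreasing function of $|x|$. For $m\le\Lambda^3$ and any $R>0$,
\begin{equation}\label{compare}
f^{(2j)}_{m+1,R}(x)\ge\tfrac12\,(x^2-K^4R^2)\,f^{(2j)}_{m,r}(x).
\end{equation}
\item $|f_{m,r}^{(2m+i)}|\le(2m)!\,r^{-i}$ for $i=0,1,2,3$.
\item If $|s|\le r$, then $f_{m+1,r}(x)\le(x-s)^2f_{m,r}(x)$.
\item If $2(r+|s|)/K\le h<r$, then $(x-s)^2f_{m,r}(x)\le f_{m+1,r-h}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ have density $g^{2m}e^{-g}/(2m)!$ on $g>0$, and let $Z=1+K/\Gamma$.
Translating $g$ by $Kr/y$ in the integral shows that
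\[
f_{m,r}(x)=\EE\,(|x|-rZ)_+^{2m},\qquad\text{so}\qquad
f_{m,r}^{(2j)}(x)=(x^{2m})^{(2j)}\;\EE\,(1-rZ/|x|)_+^{2m-2j}.
\]
Here $t_+^0$ is the indicator of $t>0$. This proves positivity and monotonicity. The
last expectation is at most $1$. It is at least $f_{m,r}(x)/x^{2m}$, which exceeds
$1/2$ when $|x|\ge K^2r$. Since $(x^{2m+2})^{(2j)}\ge x^2(x^{2m})^{(2j)}$, we obtain
\eqref{compare} for $|x|\ge K^2R$. For other $x$ the right side of \eqref{compare}
is not positive.

For (2), write $f_{m,r}^{(2m)}/(2m)!=\Pr(1/\Gamma<v)$ with $v=y/(Kr)$. The functions
$w_j(v)=v^{-j}e^{-1/v}/j!$ take values in $[0,1]$. The $v$-derivative of the
probability is $(2m+1)(2m+2)w_{2m+2}$, and
$w_j'=(j+1)(j+2)w_{j+2}-j(j+1)w_{j+1}$. So for $i\le3$ the $i$-th derivative in $v$
is bounded by $(2(2m+6)^2)^i\le K^i$.

Item (3) follows from $|x-s|\ge y$. For (4), let $y>0$ and $y'=y+h$. Then
$f_{m,r}(x)\le(y')^{2m}e^{-Kr/y'}$ and
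$(x-s)^2\le(y'+r+|s|)^2\le(y')^2e^{Kh/y'}$.
\end{proof}

\subsection{Marks}

A \emph{mark} is a triple $(z,\rho,m)$, consisting of a center $z\in\RR$, a scale
$\rho>0$ and an integer degree $m\ge0$. Write $\av{f}_T=\int f(x-z)\,d\mu_T$. The
matrix $T$ \emph{carries} the mark with parameters $(r,R,H)$ if
\begin{equation}\label{mark}
A\le H^2B\ \text{ and }\ B>0,\qquad\text{where}\quad
A=\av{f_{m+1,R}}_T+P_{m+1}^2,\quad B=\av{f_{m,r}}_T .
\end{equation}
The first term of $A$ measures the mass far from $z$. The second is there to make
\eqref{mark} stable under perturbation, however small $B$ may be. Throughout this
subsection $T$ is a Jacobi matrix that carries $(z,\rho,m)$, with
\begin{equation}\label{range}
m\le\Lambda^3,\qquad \rho\le r\le2\rho,\qquad K\rho\le R\le2K\rho,\qquad
K^2\rho\le H\le2K^2\rho .
\end{equation}
In the proofs we translate so that $z=0$.

\begin{prop}[A mark confines the first row]\label{confine}
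The matrix $T$ has an eigenvalue at distance more than $\rho$ from $z$. If
$|w-z|\le\rho/2$, then $\|(T-w)e_1\|\le K^4\rho$. If moreover $m\ge1$, then
$\|(T-w)^2e_1\|\le K^4\rho\,\|(T-w)e_1\|$.
\end{prop}

\begin{proof}
The first claim follows from $B>0$. By \eqref{compare} and \eqref{mark},
\[
\int x^2f_{m,r}\,d\mu_T\le(K^4R^2+2H^2)B\le5K^6\rho^2B .
\]
Let $i\in\{0,1\}$ with $i\le m$. Both $x^2$ and $f_{m,r}(x)/x^{2i}$ are nondecreasing
in $|x|$. Chebyshev's inequality (see the Appendix), applied to $x^{2i}\mu_T$
restricted to $|x|>r$, gives
\[
\int_{|x|>r}x^{2i+2}\,d\mu_T\le5K^6\rho^2\int_{|x|>r}x^{2i}\,d\mu_T .
\]
For $|x|>r$ we have $|x|/2\le|x-w|\le2|x|$, and for $|x|\le r$ we have
$|x-w|\le3\rho$. Hence
$\int(x-w)^{2i+2}d\mu_T\le CK^6\rho^2\int(x-w)^{2i}d\mu_T$.
\end{proof}

\begin{prop}[Steps raise the degree]\label{raise}
Suppose that $|s-z|\le K\rho/4$ and that $s$ is not an eigenvalue of $T$. Then
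$F_s(T)$ carries $(z,\rho,m+1)$ with parameters $(r-2(r+|s-z|)/K,\,R,\,H)$.
\end{prop}

\begin{proof}
By \eqref{linear} and Lemma \ref{weights}(3), the new value of $A$ is at most
$\tau^2A$. By \eqref{linear} and Lemma \ref{weights}(4), the new value of $B$ is at
least $\tau^2B$.
\end{proof}

\begin{prop}[Perturbations]\label{perturb}
Let $h=K^{-12}\rho$, and let $\tilde T$ be symmetric tridiagonal with
$\|\tilde T-T\|\le h$. Suppose that, for some $\kappa>0$,
\[
|\tilde P_j^2-\kappa P_j^2|\le K^{-6}\kappa P_j^2\qquad(1\le j\le m+1).
\]
If $\kappa\ne1$, suppose also that $a_1$ and $\tilde a_1$ are within $\rho/2$ of
$z$. Then $\tilde T$ carries the mark with parameters $(r-h,\,R+h,\,(1+1/K)H)$, and
$\tilde B\ge\kappa B/2$.
\end{prop}

\begin{proof}
Let $l\in\{m,m+1\}$, $\vartheta\ge\rho/2$ and $Y=\vartheta^{2(l-m-1)}$. We claim that
\begin{equation}\label{onesided}
\av{f_{l,\vartheta+h}}_{\tilde T}\le
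\kappa(1+CK^{-6})\av{f_{l,\vartheta}}_T+CK^{-6}\kappa P_{m+1}^2Y .
\end{equation}
Put $f=f_{l,\vartheta}$ and $\tilde f(x)=f((|x|-h)_+)$. Then $\tilde f$ is smooth,
$\tilde f\ge f_{l,\vartheta+h}$, and $\tilde f^{(2j)}(x)=f^{(2j)}((|x|-h)_+)$ for
every $j$. By Proposition \ref{expansion},
\[
\av{f}_T=\sum_{j\le m}P_j^2D_j+P_{m+1}^2E,\qquad
\av{\tilde f}_{\tilde T}=\sum_{j\le m}\tilde P_j^2\tilde D_j+\tilde P_{m+1}^2\tilde E .
\]
Terms whose index is at least the order of $T$ are absent. Here $D_j$ is a divided
difference of $f$ of order $2j$ at eigenvalues of top blocks of $T$. Also
$E=\av{e_{m+2},g(T)e_{m+2}}$, where $g(x)$ is a divided difference of order $2m+2$
at such eigenvalues and $x$. The quantities with tildes are defined in the same way.

By Weyl's inequality, corresponding eigenvalues for $T$ and $\tilde T$ differ by at
most $h$. The Hermite--Genocchi formula and Lemma \ref{weights}(1) therefore give
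$0\le\tilde D_j\le D_j$. If $\kappa\ne1$, then $D_0=\tilde D_0=0$. So in all cases
the sum for $\tilde T$ is at most $\kappa(1+K^{-6})$ times the sum for $T$.

By Lemma \ref{weights}(2), $f^{(2m+2)}/(2m+2)!$ is bounded by $Y$ and has Lipschitz
constant at most $Y/\vartheta$. The same is then true of $g$ and $\tilde g$, and
$|\tilde g-g|\le2hY/\vartheta$. In particular
$|g(x)-g(x')|\le Y(2|x-x'|/\vartheta)^{1/2}$. The operator H\"older estimate in the
Appendix gives
\[
|E|,\,|\tilde E|\le Y,\qquad |\tilde E-E|\le C(h/\vartheta)^{1/2}Y\le CK^{-6}Y .
\]
This proves \eqref{onesided}.

Taking $l=m+1$ and $\vartheta=R$ gives $\tilde A\le\kappa(1+CK^{-6})A$. Now exchange
$T$ and $\tilde T$, which replaces $\kappa$ by $1/\kappa$ and at most doubles the
factor $K^{-6}$ in the hypothesis. Taking $l=m$ and $\vartheta=r-h$ gives
\[
\kappa B\le(1+CK^{-6})\tilde B+CK^{-6}\kappa P_{m+1}^2\rho^{-2}.
\]
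Since $P_{m+1}^2\le4K^4\rho^2B$, we conclude that $\tilde B\ge\kappa(1-CK^{-2})B$.
\end{proof}

We say that a mark \emph{transfers} to a new matrix if that matrix carries it after
$r$ is decreased, and $R$ and $H$ are increased, by factors $1+O(1/K)$.

\begin{prop}[Cuts]\label{cuts}
Let $k$ be smaller than the order of $T$, and suppose that $b_k\le K^{-12}\rho$.
\begin{enumerate}
\item If $k\ge m+2$, the mark transfers to $T_{[k]}$.
\item If $k\le m$ and $\|T_{[k]}-z\|\ge K^4\rho$, the mark transfers to $T_{[k]}$.
\item If $k=1\le m$ and $|a_1-z|\le\rho/2$, the mark transfers, with degree $m-1$,
to the matrix $S$ obtained by deleting the first row and column of $T$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Replace $b_k$ by $0$ and apply Proposition \ref{perturb} with $\kappa=1$. The
products $P_1,\dots,P_{m+1}$ do not change, and the new spectral measure is that of
$T_{[k]}$.

(2) Write $\Delta f=\av{f}_T-\av{f}_{T_{[k]}}$. By Proposition \ref{expansion} and
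the Hermite--Genocchi formula,
\[
\Delta f=\frac{P_k^2}{(2k)!}\,\EE f^{(2k)}(\xi).
\]
Here $\xi$ is a uniformly random convex combination of $2k+1$ points: the
eigenvalues of $T_{[k]}$, each taken twice, and an independent sample from the
spectral measure of $T$ at the vector $e_{k+1}$. The law of $\xi$ does not depend
on $f$. By \eqref{dirichlet},
\[
\EE\xi^2\ge\frac{\|T_{[k]}\|^2}{(2k+1)(2k+2)}\ge K^7\rho^2 .
\]
Now \eqref{compare} with $j=k$, followed by Chebyshev's inequality, gives
\[
A\ge\Delta f_{m+1,R}\ge\tfrac12(\EE\xi^2-K^4R^2)\,\Delta f_{m,r}
\ge\tfrac14K^7\rho^2\,\Delta f_{m,r}\ge0 .
\]
So $\Delta f_{m,r}\le16K^{-3}B$. In passing to $T_{[k]}$, then, $B$ loses at most a
fraction $16K^{-3}$ of its value, and $A$ does not increase.

(3) For $0<t\le1$, let $T(t)$ be $T$ with $b_1$ replaced by $tb_1$. Proposition
\ref{perturb} applies with $\kappa=t^2$. So $T(t)$ carries the mark with parameters
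$(r',R',H')$ independent of $t$, and $\av{f_{m,r'}}_{T(t)}\ge t^2B/2$. We have
$(T(t)-a_1)e_1=tb_1e_2$. Hence, for any continuous $f$ that vanishes near $a_1$,
\[
\lim_{t\to0}\frac{\av{f}_{T(t)}}{t^2b_1^2}=\int\frac{f(x)}{(x-a_1)^2}\,d\mu_S .
\]
Dividing \eqref{mark} for $T(t)$ by $t^2b_1^2$ and letting $t\to0$, we get
\[
\int\frac{f_{m+1,R'}(x)}{(x-a_1)^2}\,d\mu_S+P_m(S)^2\le
(H')^2\int\frac{f_{m,r'}(x)}{(x-a_1)^2}\,d\mu_S ,
\]
and the right side is positive. By Lemma \ref{weights}(4), the integrand on the left
is at least $f_{m,(1+5/K)R'}$. By Lemma \ref{weights}(3), the integrand on the right
is at most $f_{m-1,r'}$.
\end{proof}

\subsection{The amortized bound}

\begin{theo}[Inexact sweeps]\label{inexact}
There are absolute constants $c,C>0$ with the following property. Let
$\varepsilon\le c\delta$. A run on a matrix of order $n$ that uses
$\varepsilon$-sweeps, and in which every block has norm at most $1$, contains at
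most $Cn\log\log(1/\delta)$ sweeps.
\end{theo}

Exact sweeps and cuts do not increase norms, so Theorem \ref{main}(1) is the case
$\varepsilon=0$.

\begin{proof}
We may assume that the input is a single block and that $\varepsilon=c\delta$. By
Proposition \ref{lin}(1) the run is finite, and we may complete it using exact
sweeps.

We may also assume that no shift is an eigenvalue of the corresponding $\hat T$.
Indeed, such a sweep produces $b_1=0$, and the first row takes part in no later
sweep. Move $s$ slightly, replace that zero by $b_1(F_s(\hat T))\in(0,\delta]$, and
keep all other entries. The result is still a run, with $2\varepsilon$ in place of
$\varepsilon$ and with norms at most $2$.

The run is now a binary tree. Each of its $n-1$ internal nodes is an epoch followed
by one cut, and its leaves are blocks of order one. Define the \emph{class} of a
scale $\rho$ to be $\lfloor\log_K\rho\rfloor$, and the \emph{age} of a mark to be
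the number of cuts it has survived. We attach to each block a set of marks that it
carries, starting from the empty set at the root, and maintain three properties.
\begin{enumerate}
\item[(a)] The marks attached to a block have distinct degrees and distinct classes.
\item[(b)] Each has age at most $\Lambda$, satisfies $K^{13}\delta\le\rho\le1$, and
is carried with parameters obeying \eqref{range}.
\item[(c)] When a cut produces a block, each mark $(z,\rho,m)$ of age $i$ that the
block inherits satisfies $b_1\le K^{-14}\rho$ and $|a_1-z|\le C_0\,i\,K^{-14}\rho$.
\end{enumerate}
Here $C_0$ is one more than the constant in Proposition \ref{lin}(2). By that
proposition and (c), throughout the next epoch the entry $a_1$ and all the shifts
stay within $K^{-13}\rho$ of the center of each inherited mark. We describe the
construction assuming \eqref{range}, and then check that \eqref{range} is never
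violated.

\medskip\noindent\emph{Creating marks.}
Consider an epoch of length $\ell$ with endpoint $z$. For $1\le t<\ell$, put
$\rho_t=C_1d_t/K$. By Proposition \ref{lin}(2) and $b(t)\le2d_t$, we can fix the
absolute constant $C_1\ge2$ so that
\begin{equation}\label{drift}
\sum_{t\le t'<\ell}|s_{t'}-z|\le K\rho_t/4 .
\end{equation}
Note that $\delta/K\le\rho_t\le1$. The block $T_t$ carries $(z,\rho_t,0)$ with
parameters $(2\rho_t,K\rho_t,K^2\rho_t)$. Indeed $A\le2\beta_t^2$, while by
\eqref{dt}
\[
B\ge e^{-4C_1}\mu_{T_t}\{|x-z|>d_t\}\ge\frac{\beta_t^2}{C\Lambda K^2\rho_t^2}.
\]

Let $J$ be the number of classes that occur among the $\rho_t$. By Proposition
\ref{scales},
\begin{equation}\label{length}
\ell\le1+CJ\log\Lambda .
\end{equation}
Call such a class \emph{new} if it is larger than the class of $K^{13}\delta$ and
smaller than the class of every inherited mark. For each new class, choose one time
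$t$ at which it occurs, and attach $(z,\rho_t,0)$ to $T_t$.

All but $O(1)$ of the $J$ classes are new. At the lower end this holds because
$\rho_t\ge\delta/K$. For the upper end, let $\rho$ be the smallest inherited scale.
At time $t\ge1$ the corresponding mark has degree at least one, since each sweep
raises all degrees (see the next paragraph). Proposition \ref{confine} with $w=z$,
together with \eqref{fourth}, gives $d_t\le C\sqrt\Lambda K^4\rho$. Hence
$\rho_t\le K^4\rho$.

\medskip\noindent\emph{Sweeps.}
An $\varepsilon$-perturbation has norm $O(\varepsilon)\le\delta\le K^{-13}\rho$. It
multiplies $P_j^2$ by a factor between $(1-\varepsilon)^{2j}$ and
$(1+\varepsilon)^{2j}$, and $\varepsilon\le K^{-13}$ whenever a mark is present. So
each attached mark passes through an $\varepsilon$-sweep by Propositions
\ref{perturb}, \ref{raise} and \ref{perturb}, applied in that order, and its degree
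rises by one. The hypothesis on the shift holds by (c) for inherited marks and by
\eqref{drift} for new ones. At most one mark is created at each time, and it has
degree zero, so (a) is preserved.

\medskip\noindent\emph{Cuts.}
Let $T$ be the last block of the epoch, and suppose it is cut at position $k$. Put
$a=a_1(T)$ and $D=\|T_{[k]}-a\|$. Every attached mark $(z,\rho,m)$ satisfies
$|a-z|\le K^{-13}\rho$ and $b_k\le K^{-13}\rho$. We distribute the marks as follows.
\begin{itemize}
\item If $k\ge m+2$, or if $k\le m$ and $D\ge K^5\rho$, the mark goes to the top
block, by Proposition \ref{cuts}(1) or (2).
\item If $k\le m$ and $D\le K^{-13}\rho$, it goes to the bottom block with degree
$m-k$. Here $|a_i-z|\le2K^{-13}\rho$ and $b_i\le K^{-13}\rho$ for all $i\le k$, so
Proposition \ref{cuts}(3) applies $k$ times.
\item Otherwise it is discarded. Then $m=k-1$ or $K^{-5}D<\rho<K^{13}D$, so by (a)
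this happens to $O(1)$ marks.
\end{itemize}
Let $S$ be either of the two new blocks, and let $N=\|(S-a)e_1\|$. Among the marks
sent to $S$, discard those with $\rho<K^{14}N$. By Proposition \ref{confine}, every
mark sent to $S$ has $\rho\ge K^{-4}N$, so again only $O(1)$ are lost. The others
satisfy (c), since $b_1(S)\le N$ and $|a_1(S)-a|\le N$. Finally, discard the marks
whose age now exceeds $\Lambda$. Property (a) is preserved.

\medskip\noindent\emph{The parameters stay in range.}
A mark lives through at most $\Lambda+1$ epochs, hence through $O(\Lambda^2)$
sweeps. This bounds its degree. It also bounds the number of applications of
Proposition \ref{cuts}(3), each of which lowers the degree. So the parameters are
changed $O(\Lambda^2)$ times by factors $1+O(1/K)$. The only other change comes from
the terms $2|s-z|/K$ in Proposition \ref{raise} during the epoch of creation. By
\eqref{drift}, these decrease $r$ by at most $\rho/2$ in total. The initial
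parameters are $(2\rho,K\rho,K^2\rho)$, so \eqref{range} holds at every stage, by
induction.

\medskip\noindent\emph{Counting.}
No mark is attached to a leaf, since for a block of order one (c) contradicts the
first claim of Proposition \ref{confine}. So every mark that is created is
eventually discarded. By (a) and (b), at most $\Lambda$ marks are present at any
cut. A mark discarded for its age was present at more than $\Lambda$ cuts, so there
are fewer than $n$ such marks. The other rules discard $O(1)$ marks at each cut.
Therefore $O(n)$ marks are created, and the sum of $J$ over all epochs is $O(n)$.
Summing \eqref{length} gives $O(n\log\Lambda)=O(n\log\log(1/\delta))$ sweeps.
\end{proof}

\begin{remark}
Wilkinson's shift entered only through Proposition \ref{lin}. The same bound holds
for every shift strategy that satisfies the three estimates stated there.
\end{remark}

\section{Floating point arithmetic}\label{rounding}

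The explicitly shifted sweep computes \eqref{step} by plane rotations
\cite{BMRW,Parlett}. With $g=(a_2-a_1)/2$ and $\sgn0=1$, set
\[
s=a_1-\frac{b_1^2}{g+\sgn(g)\sqrt{g^2+b_1^2}},\qquad \alpha_k=a_k-s,\qquad
\pi_n=\alpha_n,\qquad c_n=1 .
\]
For $k=n-1,\dots,1$, compute
\begin{equation}\label{rec}
r_{k+1}=\sqrt{\pi_{k+1}^2+b_k^2},\quad c_k=\frac{\pi_{k+1}}{r_{k+1}},\quad
\sigma_k=\frac{b_k}{r_{k+1}},\quad \pi_k=c_k\alpha_k-\sigma_kc_{k+1}b_k .
\end{equation}
With $r_1=|\pi_1|$, the entries of $F_s(T)$ are
\begin{equation}\label{out}
b_k'=\sigma_kr_k,\qquad a_1'=s+c_1\pi_1,\qquad
a_{k+1}'=a_k+c_{k+1}\pi_{k+1}-c_k\pi_k .
\end{equation}
The next statement is a mixed stability result, of the kind known for qd algorithms
\cite{FP}. Its constant does not depend on $n$.

\begin{prop}[Rounded sweeps]\label{mixed}
If $\|T\|\le1$, the floating point evaluation of these formulas is an $O(u)$-sweep.
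\end{prop}

\begin{proof}
There is no cancellation in the denominator of the formula for $s$, so the computed
shift is within $O(u)$ of $\omega(T)$. From now on $s$ and $\pi_k$ denote computed
values, and $r_{k+1},c_k,\sigma_k$ denote the exact functions of $\pi_{k+1}$ and
$b_k$ given in \eqref{rec}. The computed versions of the latter have relative error
$O(u)$. Hence
\[
\pi_n=\alpha_n^*,\qquad \pi_k=c_k\alpha_k^*-\sigma_kc_{k+1}b_k^*,\qquad\text{with}\quad
\alpha_k^*=a_k-s+O(u),\quad b_k^*=b_k(1+O(u)).
\]
We construct $\hat T-s$ by starting from the diagonal entries $\alpha_k^*$ and making
one correction for each $k<n$.
\begin{itemize}
\item If $\sigma_k|c_{k+1}|\le|c_k|$, set $\hat b_k=b_k$ and subtract
$(b_k^*-b_k)\sigma_kc_{k+1}/c_k$ from the $k$-th diagonal entry. Nothing is
subtracted if $c_k=0$.
\item Otherwise, set $\hat b_k=b_k^*$ and add $(b_k^*-b_k)c_k/(\sigma_kc_{k+1})$ to
the $(k+1)$-st diagonal entry.
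\end{itemize}
Each diagonal entry receives at most two corrections, each of size $O(u)$. So
$\hat T$ is an $O(u)$-perturbation of $T$.

Run \eqref{rec} exactly on $\hat T$. Using $\pi_{k+1}=b_kc_k/\sigma_k$, downward
induction shows that it produces $\hat\pi_{k+1}=\pi_{k+1}\hat b_k/b_k$, and hence the
same $c_k$ and $\sigma_k$. At the end it produces $\hat\pi_1=\pi_1$. All the factors
in \eqref{out} thus agree with their exact counterparts for $\hat T$ to relative
accuracy $O(u)$. So the computed output is an $O(u)$-perturbation of $F_s(\hat T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{float}]
Consider an initial segment of the run in which all blocks have norm at most $1$. By
Proposition \ref{mixed} and Theorem \ref{inexact}, it contains
$O(n\log\log(1/\delta))$ sweeps. Each of them increases the norm by $O(u)$. If $c$ is
small, all norms in the segment are therefore at most $3/4$, and the next move again
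produces blocks of norm at most $1$. By induction the bound applies to the whole run.
\end{proof}

\section{Appendix: divided differences}

We use three known facts.

\medskip\noindent(Chebyshev) If $\varphi$ and $\psi$ are nondecreasing functions of
$|x|$ and $\xi$ is a bounded random variable, then
$\EE\,\varphi(\xi)\psi(\xi)\ge\EE\varphi(\xi)\,\EE\psi(\xi)$.

\medskip\noindent(Hermite--Genocchi, see \cite{dB}) For smooth $f$, the divided
difference at $x_0,\dots,x_p$ is $f[x_0,\dots,x_p]=\EE f^{(p)}(\xi)/p!$, where
$\xi=\sum t_ix_i$ and $(t_0,\dots,t_p)$ is uniform on the standard simplex. For this
variable,
\begin{equation}\label{dirichlet}
\EE\xi^2=\frac{(\sum x_i)^2+\sum x_i^2}{(p+1)(p+2)} .
\end{equation}

\noindent(Operator H\"older estimate, Aleksandrov and Peller \cite{AP}) If
$|g(x)-g(x')|\le M|x-x'|^{1/2}$ on $\RR$, then
$\|g(T)-g(\tilde T)\|\le CM\|T-\tilde T\|^{1/2}$ for symmetric matrices $T,\tilde T$
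of any order, with an absolute constant $C$.

\medskip
The following is a form of the classical error formula for Gauss quadrature. Let
$\Theta_j$ be the list of eigenvalues of $T_{[j]}$, with $\Theta_0$ empty.

\begin{prop}\label{expansion}
Let $T$ be symmetric tridiagonal of order $n$, and let $f$ be smooth. For
$1\le k\le n$,
\[
\int f\,d\mu_{T_{[k]}}=\sum_{j<k}P_j^2\,f[\Theta_j,\Theta_{j+1}].
\]
For $1\le k<n$ and $g(x)=f[\Theta_k,\Theta_k,x]$,
\[
\int f\,d\mu_T=\int f\,d\mu_{T_{[k]}}+P_k^2\,\av{e_{k+1},g(T)e_{k+1}} .
\]
\end{prop}

\begin{proof}
Let $\chi_k$ be the characteristic polynomial of $T_{[k]}$. The $(1,k)$ entry of
$(\zeta-T_{[k]})^{-1}$ is $P_{k-1}/\chi_k(\zeta)$. Block inversion then gives
\[
(\zeta-T)^{-1}_{11}=(\zeta-T_{[k]})^{-1}_{11}
+\frac{P_k^2}{\chi_k(\zeta)^2}\,(\zeta-T)^{-1}_{k+1,k+1}.
\]
With $T_{[k+1]}$ in place of $T$, the last term is $P_k^2/(\chi_k\chi_{k+1})$. Hence
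$(\zeta-T_{[k]})^{-1}_{11}=\sum_{j<k}P_j^2/(\chi_j\chi_{j+1})$. For polynomial $f$,
multiply the two identities by $f(\zeta)/(2\pi i)$ and integrate over a large circle.
The general case follows by approximating $f$ by polynomials in $C^{2k}$ on an
interval containing the spectrum.
\end{proof}

\end{document}
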